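\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{a4wide,times,amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ben}{\begin{enumerate}[{\rm (1)}]}
\newcommand{\een}{\end{enumerate}}
\def\rr{{\mathbb R}}\def\zz{{\mathbb Z}}\def\cc{{\mathbb C}}
\def\e{{\rm e}}\def\i{{\rm i}}\def\d{{\rm d}}\def\tr{{\rm tr}}
\def\cO{{\cal O}}\def\cQ{{\cal Q}}\def\cS{{\cal S}}\def\cI{{\cal I}}
\def\cE{{\cal E}}\def\cP{{\cal P}}\def\cR{{\cal R}}
\def\fh{{\mathfrak h}}\def\fm{{\mathfrak m}}
\def\ES{{\rm ES}}\def\FCS{{\rm FCS}}\def\VAR{{\rm VAR}}
\def\la{\langle}\def\ra{\rangle}
\def\qed{\hfill$\Box$\medskip}

\begin{document}
\title{Euler scale fluctuations in interacting spin chains\\ and block Jacobi matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
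\maketitle

{\small
{\bf Abstract.} We consider an arbitrary translation invariant quantum spin chain with finite range Hamiltonian
$$
\sum_{x\in\zz}h_x
$$
at an arbitrary positive temperature. We show that its Liouvillean is a Jacobi matrix with constant operator valued coefficients and bounded off-diagonal entries. This matrix determines a bounded self-adjoint velocity operator $v$ on the Hilbert space of conserved charges. We prove that the Euler scaling limit of all two-point functions exists and is given by the unitary group $\e^{\i\kappa v}$. The existence of this limit was left open by Doyon, whose theory of hydrodynamic projections uses a Banach limit in its place. We then prove that the fluctuations of conserved densities and of time integrated currents are asymptotically Gaussian and follow the linearized Euler equation generated by $v$. In particular, the Green-Kubo conductance exists and is given by a Landauer formula involving $|v|$. For temperature differences of order $t^{-1/2}$, where $t$ is the observation time, the Evans-Searles, full counting statistics and variational entropic functionals have a common limit, which we compute. No integrability, ergodicity or weak coupling assumption is made.}

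\section{Introduction}

When space and time are rescaled by the same large factor, the equilibrium fluctuations of a many-body system are expected to become Gaussian and to obey a closed linear hyperbolic system for the conserved quantities \cite{Sp2}. This has been established for solvable systems such as hard rods \cite{Sp1} and for dynamics with added noise \cite{OX}. For the Hamiltonian dynamics of a general quantum spin chain, the closest earlier work is that of Doyon \cite{Do}. He studies the Fourier transformed two-point function $S_{A,B}(\kappa/t,t)$ as $t\to\infty$, and points out \cite[Section 3]{Do} that neither its limit nor any Ces\`aro version of it is known to exist. Using a Banach limit instead, he shows that only the projections of $A$ and $B$ on the conserved charges contribute. He also derives an Euler equation for each local conserved density. These equations do not form a closed system, since the projected current of a local density need not be local. The extensions to higher dimensions \cite{AD,Am} also rest on Banach limits. In this paper we prove that the limit exists for every chain, we obtain a closed equation on the whole space of conserved charges, and we prove the accompanying central limit theorem.

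The method resembles that used in the work of Jak\v si\'c, Landon and Pillet \cite{JLP} on XY chains, where ballistic fluctuations are read off from a Jacobi matrix associated to the chain. The two half-lines are coupled through a single entry of this matrix, and after a rescaling of time the large time limit is reduced to strong convergence of bounded operators. In \cite{JLP} the Jacobi matrix is supplied by the Jordan-Wigner transformation, which restricts their method to free fermions. Our main observation is that {\em every} chain has a Jacobi matrix, provided operator valued entries are allowed, and that its off-diagonal entry is bounded.

Sections \ref{sec-conf} and \ref{sec-td} introduce the model and list the known results on one-dimensional Gibbs states that we use. The Jacobi matrix is described in Section \ref{sec-jac}. Sections \ref{sec-euler} and \ref{sec-ent} contain the limit theorems, and are followed by remarks and examples. All proofs are collected in Section \ref{sec-proofs}.

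\subsection{The confined chain}\label{sec-conf}

Each site of $\zz$ carries the algebra ${\rm M}_d(\cc)$. We write $\cO_\Lambda$ for the $C^\ast$-algebra of $\Lambda\subset\zz$, set $\cO=\cO_\zz$, and denote by $\cO_{\rm loc}$ the local observables. The algebras of half-lines are $\cO_{\le x}$ and $\cO_{\ge x}$, and $A_x$ is the translate of $A$ by $x$ sites. Fix a self-adjoint $h\in\cO_{[0,1]}$ and $\beta\in[0,\infty[$. The chain confined to $[-M,M]$ has Hamiltonian, dynamics and Gibbs state
\[
H_M=\sum_{x=-M}^{M-1}h_x,\qquad \tau_M^z(A)=\e^{\i zH_M}A\e^{-\i zH_M},\qquad
\omega_M=\frac{\e^{-\beta H_M}}{\tr\,\e^{-\beta H_M}}.
\]
Any finite range interaction which is translation invariant or periodic takes this form after grouping sites. The energy flux is $\Phi=\i[h_{-1},h_0]$. Away from the ends of the chain, $\i[H_M,h_x]=\Phi_x-\Phi_{x+1}$. Since $\Phi$ is a commutator with $H_M$, we have $\omega_M(\Phi)=0$.

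To drive the chain, fix a real step function $b$ with compact support and finitely many jumps. Given an observation time $t\ge1$ and $M$ large, put the bond $x$ at inverse temperature $\beta+t^{-1/2}b(x/t)$:
\begin{equation}\label{rho}
\rho=\frac{\e^{-\beta H_M-\cS}}{\tr\,\e^{-\beta H_M-\cS}},\qquad \cS=t^{-1/2}\sum_xb(x/t)h_x+{\rm const}.
\end{equation}
The entropy produced up to time $t$ is $\tau_M^t(\cS)-\cS=\int_0^t\tau_M^u(\sigma)\d u$, where
\begin{equation}\label{sigma}
\sigma=t^{-1/2}\sum_x\big(b(x/t)-b((x-1)/t)\big)\Phi_x.
\end{equation}
The number of non-zero terms in \eqref{sigma} is bounded in $t$. Following \cite{JLP}, we consider for $\alpha\in\rr$ the Evans-Searles, full counting statistics and variational functionals
\begin{align*}
\ES_{t,M}(\alpha)&=\log\tr\big(\rho\,\e^{-\alpha(\tau_M^t(\cS)-\cS)}\big),\\
\FCS_{t,M}(\alpha)&=\log\tr\big(\rho^{1-\alpha}\tau_M^t(\rho)^\alpha\big),\\
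\VAR_{t,M}(\alpha)&=\log\tr\,\e^{\log\rho-\alpha(\tau_M^t(\cS)-\cS)}.
\end{align*}
The first is the cumulant generating function of one measurement of the entropy produced. The second is that of the difference of two measurements of $-\log\rho$, made at times $0$ and $t$.

\subsection{Thermodynamic limit}\label{sec-td}

We use the following results of Araki \cite{Ar}. For the form of Part (1) given here see \cite{BCP}, and for the uniformity in Part (2) see also \cite[Theorem III.2]{GN}. Throughout, $C$ and $c$ denote positive constants.

\begin{proposition}\label{araki}
\ben
\item Let $H'=\sum h'_x$ be a finite sum of self-adjoint $h'_x\in\cO_{[x,x+1]}$, and let $H'_n$ be its part inside $[-n,n]$. If $z\in\cc$ and $|z|\|h'_x\|\le r$ for all $x$, then for $A\in\cO_{[-n,n]}$ and $m\ge0$,
\begin{gather*}
\|\e^{\i zH'}A\e^{-\i zH'}\|\le C^{n+1}\|A\|,\\
\|\e^{\i zH'}A\e^{-\i zH'}-\e^{\i zH'_{n+m}}A\e^{-\i zH'_{n+m}}\|\le\frac{C^{n+m+1}}{\lfloor m/2\rfloor!}\|A\|,
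\end{gather*}
where $C$ depends only on $r$.
\item $\omega_M$ converges to a translation invariant state $\omega$, the unique KMS state of $\tau^t=\lim\tau_M^t$ at inverse temperature $\beta$. With $\omega(A;B)=\omega(AB)-\omega(A)\omega(B)$,
\begin{equation}\label{cluster}
|\omega(A;B)|\le C\e^{-cn}\|A\|\|B\|\qquad(A\in\cO_{\le x},\ B\in\cO_{\ge x+n}).
\end{equation}
\item The pressure $p(\beta)=\lim(2M)^{-1}\log\tr\,\e^{-\beta H_M}$ is real-analytic on $\rr$, and $p'(\beta)=-\omega(h)$.
\een
\end{proposition}

Let $\cO_\infty$ be the set of $A\in\cO$ for which all the norms
\[
\|A\|_\gamma=\|A\|+\sup_{n\ge0}\e^{\gamma n}\,{\rm dist}(A,\cO_{[-n,n]}),\qquad\gamma>0,
\]
are finite. It is a $\ast$-algebra which contains the inverses of its invertible elements, and $\cO_{\rm loc}$ is dense in it for each of these norms. Write $A\in\cO_\infty$ as a telescoping sum of local observables and apply Part (1). It follows that $z\mapsto\tau^z(A)$ is entire and that $\tau^z$ is an algebra automorphism of $\cO_\infty$, with $\|\tau^z(A)\|_\gamma$ locally bounded in $z$. The same holds for the dynamics $\tau_0$ obtained by deleting the bond $h_0$. We denote the generators of $\tau$ and $\tau_0$ by $\delta$ and $\delta_0$.

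For self-adjoint $V\in\cO_\infty$ and $s\in\rr$, let $E_V(s)$ solve
\[
\partial_sE_V(s)=E_V(s)\tau^{\i\beta s}(V),\qquad E_V(0)=1.
\]
It is an invertible element of $\cO_\infty$. Its finite volume version is $\e^{s(-\beta H_M+V)}\e^{s\beta H_M}$. We choose the constant in \eqref{rho} so that $\omega(\cS)=0$, and set $\cS'=\tau^t(\cS)$ and $Z_t=\omega(E_{-\cS}(1))$. As $M\to\infty$, the state $\rho$ and the three functionals converge to
\begin{equation}\label{td}
\begin{aligned}
\rho(A)&=\omega\big(AE_{-\cS}(1)\big)/Z_t,\\
\ES_t(\alpha)&=\log\omega\big(\e^{\alpha(\cS-\cS')}E_{-\cS}(1)\big)-\log Z_t,\\
\FCS_t(\alpha)&=\log\omega\big(E_{-\cS}(1-\alpha)^\ast\,\tau^t(E_{-\cS}(\alpha))\big)-\log Z_t,\\
\VAR_t(\alpha)&=\log\omega\big(E_{-(1-\alpha)\cS-\alpha\cS'}(1)\big)-\log Z_t.
\end{aligned}
\end{equation}
Indeed, these identities hold in finite volume by cyclicity of the trace, and pass to the limit by Proposition \ref{araki}.

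\subsection{The Jacobi matrix of a chain}\label{sec-jac}

We let $\cO$ act in the GNS space of $\omega$, with cyclic vector $\Omega$. The Liouvillean $L$ and the translation $T$ are defined by $\e^{\i tL}A\Omega=\tau^t(A)\Omega$ and $TA\Omega=A_1\Omega$. Let $P_x$ be the orthogonal projection on the closure of $\cO_{\le x}\Omega$, and set
\[
D_x=P_x-P_{x-1},\qquad\fm={\rm Ran}\,D_0,\qquad\fh=\Omega^\perp.
\]
For $\psi\in\fh$ we write $\psi(x)=T^{-x}D_x\psi\in\fm$ and $\hat\psi(k)=\sum_x\e^{\i kx}\psi(x)$. When $\psi=(A-\omega(A))\Omega$ we write $\hat A(k)$ for $\hat\psi(k)$, and $[A]$ for $\hat A(0)$.

\begin{theorem}\label{jacobi}
\ben
\item The map $\psi\mapsto(\psi(x))_{x\in\zz}$ is unitary from $\fh$ onto $\ell^2(\zz;\fm)$. For $A\in\cO_\infty$ one has $\|D_xA\Omega\|\le C\e^{-c|x|}\|A\|_1$.
\item There are a self-adjoint operator $\lambda$ and a bounded operator $J$ on $\fm$ such that
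\[
(L\psi)(x)=J\psi(x-1)+\lambda\psi(x)+J^\ast\psi(x+1),\qquad\|J\|\le\|h\|+\|\tau^{\i\beta/2}(h)\|.
\]
\item Let $L(k)=\lambda+\e^{\i k}J+\e^{-\i k}J^\ast$. For $A,B\in\cO_\infty$ and all $k,t\in\rr$,
\begin{equation}\label{SAB}
S_{A,B}(k,t):=\sum_{x\in\zz}\e^{\i kx}\omega\big(\tau^t(A_x)^\ast;B\big)=\la\hat A(k),\e^{-\i tL(k)}\hat B(k)\ra.
\end{equation}
\item The set $\{[A]\,|\,A\in\cO_{\rm loc}\}$ is dense in $\fm$.
\een
\end{theorem}

By Parts (3) and (4), $\fm$ is the completion of the local observables for the form $\la[A],[B]\ra=\sum_x\omega(A_x^\ast;B)$. This is the Hilbert space of extensive observables of \cite{Sp2,Do}, and $\e^{\i tL(0)}$ is the time evolution on it. The space of {\em conserved charges} is $\cQ={\rm Ker}\,L(0)$. With $\Pi$ the orthogonal projection on $\cQ$, we define the {\em velocity operator}
\[
v=\Pi\,\i(J^\ast-J)\,\Pi.
\]
It is self-adjoint on $\cQ$ and $\|v\|\le2\|J\|$.

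\subsection{The large time limit: Euler equations}\label{sec-euler}

We call a self-adjoint $q\in\cO_\infty$ a conserved density with current $j$ if $\delta(q)=j-j_1$, where $j\in\cO_\infty$ is self-adjoint. The energy $h$, with current $\Phi$, is an example. Our first main result is:

\begin{theorem}\label{euler}
Let $A,B\in\cO_\infty$ and $\kappa\in\rr$.
\ben
\item The Euler scaling limit exists:
\[
\lim_{t\to\infty}\frac1t\int_0^tS_{A,B}(\kappa/u,u)\,\d u=\la\Pi[A],\e^{\i\kappa v}\Pi[B]\ra.
\]
\item If $[A]\in\cQ$ or $[B]\in\cQ$, then $S_{A,B}(\kappa/t,t)$ has the same limit without averaging.
\item If $q$ is a conserved density with current $j$, then $[q]\in\cQ$ and $v[q]=\Pi[j]$.
\een
\end{theorem}

{\bf Remark 1.} The average in Part (1) cannot be dropped in general. For spins $1/2$ with $h=\sigma_0^{(3)}$, $\beta=0$ and $A=B=\sigma_0^{(1)}$, one has $S_{A,B}(k,t)=\cos2t$.

{\bf Remark 2.} Part (3) identifies $v$ with the flux Jacobian of hydrodynamics. Part (1) determines $v$ on all of $\cQ$, including charges that have no local density.

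{\bf Remark 3.} If a finite range chain is made nearest neighbor by grouping $r$ sites, its two-point function is $\sum_{m=0}^{r-1}\e^{\i km}S_{A_m,B}(rk,t)$. Here $S$ refers to the grouped chain and $A_m$ to the original translations. Hence the limit exists for the original chain as well.
\medskip

We turn to the full distribution of the fluctuations. For $A\in\cO_\infty$ and a real, compactly supported, Riemann integrable $f$, the fluctuation field is
\[
\xi_t(f,A)=t^{-1/2}\sum_xf(x/t)\big(A_x-\omega(A)\big).
\]
Let $q$ be a conserved density with current $j$, let $A=A^\ast$, $s\ge0$, and let $\theta$ be the Heaviside function. To each of the following families $F_t$ we attach a {\em profile} $g\in L^2(\rr,\d y;\cQ)$:
\begin{align}
F_t&=\tau^{st}(\xi_t(f,q)), & g(y)&=f(y+sv)[q],\label{F1}\\
F_t&=\int_0^s\tau^{ut}(\xi_t(f,A))\,\d u, & g(y)&=\int_0^sf(y+uv)\Pi[A]\,\d u,\label{F2}\\
F_t&=t^{-1/2}\int_0^{st}\big(\tau^u(j)-\omega(j)\big)\d u, & g(y)&=\big(\theta(y+sv)-\theta(y)\big)[q].\label{F3}
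\end{align}
The profile in \eqref{F1} solves $\partial_sg=v\partial_yg$, which is the linearized Euler equation acting on test functions. Our second main result is:

\begin{theorem}\label{clt}
Let $F^1_t,\dots,F_t^n$ be finite real linear combinations of the families \eqref{F1}--\eqref{F3}, and let $g_1,\dots,g_n$ be the same combinations of the profiles.
\ben
\item $\lim_{t\to\infty}\omega(F_t^lF_t^m)=\la g_l,g_m\ra$, and this number is real.
\item The limit is a commutative Gaussian field:
\[
\lim_{t\to\infty}\omega\big(\e^{\i F_t^1}\cdots\e^{\i F_t^n}\big)=\exp\Big(-\frac12\|g_1+\dots+g_n\|^2\Big).
\]
\een
\end{theorem}

For $w\in\rr$, the functions $\theta(y+sw)-\theta(y)$ and $\theta(y+s'w)-\theta(y)$ have inner product $|w|\min(s,s')$. Let $\mu$ be the spectral measure of $v$ for $[h]$. We obtain:

\begin{corollary}\label{gk}
\ben
\item In the sense of Theorem \ref{clt}, the integrated currents \eqref{F3} converge jointly to Brownian motions with covariance $\min(s,s')\la[q],|v|[q']\ra$.
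\item The Green-Kubo conductance exists and satisfies the Landauer formula
\[
G:=\lim_{t\to\infty}\frac1{2t}\int_0^t\!\!\int_0^t\omega\big(\tau^u(\Phi)\tau^{u'}(\Phi)\big)\d u\,\d u'=\frac12\int|w|\,\d\mu(w).
\]
\item The Drude weight ${\cal D}=\|\Pi[\Phi]\|^2$ equals $\int w^2\d\mu(w)$. Hence ${\cal D}\le2\|v\|G$ and $2G\le\|[h]\|\,{\cal D}^{1/2}$.
\een
\end{corollary}

The covariance in Part (1) is known as the Drude self-weight. Its expression through the modulus of the flux Jacobian was predicted on hydrodynamic grounds \cite{DS,DM}.

\subsection{The large time limit: Entropic functionals}\label{sec-ent}

In \cite{JLP} the coincidence of the limiting functionals is called the entropic identity, and for XY chains it is shown to characterize reflectionless Jacobi matrices. Under the driving \eqref{rho} it holds for every translation invariant chain.

\begin{theorem}\label{ent}
\ben
\item For all $\alpha\in\rr$,
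\[
\lim_{t\to\infty}\ES_t(\alpha)=\lim_{t\to\infty}\FCS_t(\alpha)=\lim_{t\to\infty}\VAR_t(\alpha)=-\alpha(1-\alpha)\Sigma_b,
\]
where
\[
\Sigma_b=\frac12\iint|b(y+w)-b(y)|^2\,\d y\,\d\mu(w).
\]
If the jumps of $b$ have sizes $\Delta_i$ and are more than $\|v\|$ apart, then $\Sigma_b=G\sum_i\Delta_i^2$.
\item Suppose that $b(y)=\frac12\Delta\,{\rm sgn}\,y$ near $[-\|v\|,\|v\|]$ with $\Delta\ne0$, so that the inverse temperature jumps by $\Delta\beta=t^{-1/2}\Delta$ across the origin. Then
\[
\lim_{t\to\infty}\frac1{t\,\Delta\beta}\int_0^t\rho(\tau^u(\Phi))\,\d u=G.
\]
\een
\end{theorem}

Thus, for both measurement protocols, the entropy produced is asymptotically Gaussian with mean $\Sigma_b$ and variance $2\Sigma_b$.

\subsection{Remarks}

The operator $\lambda$ contains the whole complexity of the many-body dynamics, and we use nothing about it beyond self-adjointness. In particular, no gap or rate of relaxation is needed. What matters is that $[L,P_0]$ is bounded. This plays the role of the finite rank commutator in \cite{JLP}, and makes $tL(\kappa/t)$ a bounded perturbation of $tL(0)$, uniformly in $t$.

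Several ingredients have precedents. The decomposition $\sum_xD_x$ is a non-commutative version of the martingale decomposition of a stationary process \cite{Go}. At infinite temperature, $\|D_x\tau^t(A)\Omega\|^2$ is the distribution of the right endpoint of a spreading operator \cite{NVH}, and hopping estimates for this endpoint were used to prove light cone bounds in \cite{CL,Tr}. Lemma \ref{average} below is a variant of the averaging theorem of Kurtz \cite{Ku}. Lemma \ref{static} is the static central limit theorem of \cite{GV,Ma}. We include proofs of both in the form we need.

We do not determine $\cQ$, which depends on the model. Nor do we treat a temperature difference that stays fixed as $t\to\infty$. Theorem \ref{ent} concerns the regime in which the total entropy produced is of order one.

\subsection{Examples}

{\em XY chain.} Let $h=\frac12(\sigma_0^{(1)}\sigma_1^{(1)}+\sigma_0^{(2)}\sigma_1^{(2)})$ and $\varepsilon(k)=2\cos k$. By Wick's theorem, $\mu$ is the image of the measure $\varepsilon^2\cosh^{-2}(\beta\varepsilon/2)\,\d k/8\pi$ on $[-\pi,\pi]$ under $k\mapsto\varepsilon'(k)$. Hence
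\[
G=\frac1{8\pi}\int_{-2}^2\frac{E^2\,\d E}{\cosh^2(\beta E/2)}.
\]
This is the linearization of the Landauer-B\"uttiker formula of \cite{JLP} with transmission probability one.

{\em XYZ chain.} Let $h=\sum_{a=1}^3c_a\sigma_0^{(a)}\sigma_1^{(a)}$. The total energy flux is conserved \cite{ZNP}, so ${\cal D}=\|[\Phi]\|^2$ is a static quantity. At $\beta=0$ it equals $4\sum_{a\ne a'}c_a^2c_{a'}^2$. Whenever ${\cal D}\ne0$, the limiting Brownian motion of the transferred energy is non-degenerate.

\section{Proofs}\label{sec-proofs}

We use the following standard facts \cite{BR}. The modular operator of $\omega$ is $\e^{-\beta L}$. The modular conjugation $\cI$ is an anti-unitary involution fixing $\Omega$, the algebra $\cI\cO\cI$ commutes with $\cO$, and
\begin{equation}\label{modular}
A^\ast\Omega=\cI\e^{-\beta L/2}A\Omega=\cI\tau^{\i\beta/2}(A)\Omega\qquad(A\in\cO_\infty).
\end{equation}

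\subsection{The half-line projections}

\begin{lemma}\label{proj}
There is a bounded linear map $\cP:\cO\to\cO_{\le0}$ such that $P_0A\Omega=\cP(A)\Omega$. It maps $\cO_\infty$ into itself, and
\[
\|\cP(A_n)-\omega(A)\|\le C\e^{-cn}\|A\|_1\qquad(A\in\cO_\infty,\ n\ge0).
\]
\end{lemma}

{\bf Proof.} Let $E=E_{\beta h}(1/2)$. The state $\omega_0(A)=\omega(E^\ast AE)/\omega(E^\ast E)$ is the limit of the Gibbs states of $H_M-h_0$. It is therefore a $\tau_0$-invariant KMS state for $\tau_0$, and a product $\omega_l\otimes\omega_r$ on $\cO_{\le0}\otimes\cO_{\ge1}$. With $R=\omega(E^\ast E)^{1/2}E^{-1}$, the KMS condition gives
\[
\omega(A)=\omega_0(R^\ast AR)=\omega_0(A\Gamma),\qquad\Gamma=R\,\tau_0^{\i\beta}(R^\ast)=\tau_0^{\i\beta/2}(R_1R_1^\ast),
\]
where $R_1:=\tau_0^{-\i\beta/2}(R)$. Both $\Gamma$ and $R_1$ are invertible in $\cO_\infty$.

The conditional expectation $\cE={\rm id}\otimes\omega_r:\cO\to\cO_{\le0}$ preserves $\cO_\infty$ and commutes with $\tau_0^z$ on it. Since $\cE(R_1R_1^\ast)\ge\|R_1^{-1}\|^{-2}$, the element $\cE(\Gamma)=\tau_0^{\i\beta/2}(\cE(R_1R_1^\ast))$ is invertible in $\cO_\infty\cap\cO_{\le0}$. Define
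\[
\cP(A)=\cE(A\Gamma)\,\cE(\Gamma)^{-1}.
\]
This map preserves $\cO_\infty$. For $X\in\cO_{\le0}$,
\[
\omega(X^\ast A)=\omega_l\big(X^\ast\cE(A\Gamma)\big)=\omega_l\big(X^\ast\cP(A)\cE(\Gamma)\big)=\omega\big(X^\ast\cP(A)\big),
\]
and so $P_0A\Omega=\cP(A)\Omega$.

To prove the estimate we may assume $\omega(A)=0$, $\|A\|_1\le1$ and $m=\lfloor n/3\rfloor\ge1$. Choose $B\in\cO_{\ge2m}$ with $\omega(B)=0$, and $\Gamma',\Gamma''\in\cO_{[-m,m]}$, which approximate $A_n$, $\Gamma$ and $\Gamma^{-1}$ to within $C\e^{-m}$. For $X\in\cO_{[1,m]}$ set $\varphi(X)=\omega_r(BX)=\omega(BX\Gamma^{-1})$. By \eqref{cluster},
\[
|\varphi(X)|\le|\omega(X\Gamma'';B)|+C\e^{-m}\|X\|\le C\e^{-cm}\|X\|.
\]
The slice map ${\rm id}\otimes\varphi$ has norm $\|\varphi\|$, and $\cE(B\Gamma')=({\rm id}\otimes\varphi)(\Gamma')$. Hence $\|\cE(A_n\Gamma)\|\le C\e^{-cm}$. \qed

{\bf Proof of Theorem \ref{jacobi}.} (1) We have $TP_xT^{-1}=P_{x+1}$. For $n\ge0$, the definition of $\|A\|_1$ and Lemma \ref{proj} give
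\[
\|(1-P_n)A\Omega\|\le\e^{-n}\|A\|_1,\qquad\|P_{-n}(A-\omega(A))\Omega\|\le C\e^{-cn}\|A\|_1.
\]
This proves the estimate and shows that $\sum_xD_x$ is the projection on $\fh$.

(2) The space $\cO_\infty\Omega$ is dense, lies in the domain of $L$ and is invariant under $\e^{\i tL}$. It is therefore a core for $L$. By Lemma \ref{proj} it is invariant under every $P_x$, and $P_0$ maps it onto $(\cO_\infty\cap\cO_{\le0})\Omega$. For $A\in\cO_\infty\cap\cO_{\le0}$,
\[
LA\Omega=-\i\delta_0(A)\Omega+[h,A]\Omega,\qquad\delta_0(A)\in\cO_{\le0},\quad[h,A]\in\cO_{\le1}.
\]
By \eqref{modular}, $Ah\Omega=\cI\tau^{\i\beta/2}(h)\cI A\Omega$. Thus $LA\Omega\in{\rm Ran}\,P_1$ and
\[
\|(1-P_0)LA\Omega\|\le\|[h,A]\Omega\|\le\big(\|h\|+\|\tau^{\i\beta/2}(h)\|\big)\|A\Omega\|.
\]
On the core we therefore have $D_yLD_x=0$ for $y\ge x+2$, and by symmetry also for $y\le x-2$. Moreover, $T^{-1}D_1LD_0$ extends to an operator $J$ on $\fm$ with the stated bound.

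Define a bounded self-adjoint operator by $(L_{\rm hop}\psi)(x)=J\psi(x-1)+J^\ast\psi(x+1)$ and $L_{\rm hop}\Omega=0$. For $\psi$ in the core, $(L-L_{\rm hop})D_x\psi\in{\rm Ran}\,D_x$. Being symmetric, $L-L_{\rm hop}$ commutes with $D_x$ on the core, and hence each $D_x$ reduces this self-adjoint operator. It also commutes with $T$, so it acts as one self-adjoint operator $\lambda$ on every copy of $\fm$.

(3) The Fourier transform turns $T$ into $\e^{\i k}$ and $L$ into $L(k)$. Hence
\begin{equation}\label{fiber}
\widehat{\tau^t(A)}(k)=\e^{\i tL(k)}\hat A(k)
\end{equation}
for almost all $k$. Both sides are continuous in $k$, so \eqref{fiber} holds for all $k$. Since
\[
\omega(A_x^\ast;B)=\int_{-\pi}^\pi\e^{-\i kx}\la\hat A(k),\hat B(k)\ra\frac{\d k}{2\pi},
\]
Fourier inversion and \eqref{fiber} give \eqref{SAB}. For later use, note that by Part (1) the left side of \eqref{fiber} is entire in $t$. So $\hat A(k)$ is an entire vector for $L(k)$, and \eqref{fiber} holds for complex $t$.

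(4) If $A\in\cO_\infty$, then $D_0A\Omega=B\Omega$ for some $B\in\cO_\infty$ by Lemma \ref{proj}, and $[B]=D_0A\Omega$. These vectors are dense in $\fm$. Since $\|[B]\|\le C\|B\|_1$, local observables suffice. \qed

\subsection{Basic formulas}

Set $W=\i(J^\ast-J)$, so that $v=\Pi W\Pi$ and
\begin{equation}\label{taylor}
\|tL(\kappa/t)-(tL(0)-\kappa W)\|\le\|J\|\kappa^2/t.
\end{equation}

\begin{lemma}\label{average}
Let $\kappa,s\in\rr$. As $t\to\infty$:
\ben
\item $\e^{\i stL(\kappa/t)}\phi\to\e^{-\i s\kappa v}\phi$ for $\phi\in\cQ$.
\item $\int_0^s\e^{\i utL(\kappa/t)}\phi\,\d u\to0$ for $\phi\perp\cQ$.
\item $t^{-1}\int_0^t\e^{-\i uL(\kappa/u)}\phi\,\d u\to0$ for $\phi\perp\cQ$.
\een
\end{lemma}

{\bf Proof.} By \eqref{taylor} we may replace $tL(\kappa/t)$ by $L_{t,\kappa}=tL(0)-\kappa W$. If $\phi=L(0)\eta$, then $\phi=t^{-1}(L_{t,\kappa}+\kappa W)\eta$, and so
\[
\Big\|\int_a^{a'}\e^{\pm\i uL_{t,\kappa}}\phi\,\d u\Big\|\le t^{-1}\big(2+|\kappa||a'-a|\|W\|\big)\|\eta\|.
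\]
The range of $L(0)$ is dense in $\cQ^\perp$. Approximating by step functions, we get
\begin{equation}\label{osc}
\int_a^{a'}\e^{\pm\i uL_{t,\kappa}}\phi(u)\,\d u\to0
\end{equation}
for every continuous $\cQ^\perp$-valued function $\phi(\cdot)$. This proves (2). For $\phi\in\cQ$, differentiation in $s$ gives
\[
\e^{-\i sL_{t,\kappa}}\e^{-\i s\kappa v}\phi-\phi=\i\kappa\int_0^s\e^{-\i uL_{t,\kappa}}(1-\Pi)W\e^{-\i u\kappa v}\phi\,\d u,
\]
and (1) follows from \eqref{osc}.

The expression in (3) equals $\int_0^1\e^{-\i sL_{t,\kappa/s}}\phi\,\d s+o(1)$. Discard $[0,a_0]$ and divide $[a_0,1]$ into intervals $[a,a']$ of length at most $\epsilon$. On such an interval, replacing $\kappa/s$ by $\kappa/a$ changes the unitary by at most $|\kappa|\|W\|\epsilon/a_0$, and then \eqref{osc} applies. Let $t\to\infty$, $\epsilon\to0$ and $a_0\to0$, in this order. \qed

For $\psi\in\fh$, define $(\cR_t\psi)(\kappa)=t^{-1/2}\hat\psi(\kappa/t)$ if $|\kappa|\le\pi t$, and $(\cR_t\psi)(\kappa)=0$ otherwise. The map $\cR_t$ is an isometry into $L^2(\rr,\d\kappa/2\pi;\fm)$. We say that a family $F_t\in\cO_\infty$ with $\omega(F_t)=0$ {\em has profile} $g\in L^2(\rr,\d y;\fm)$ if $\cR_tF_t\Omega$ converges in norm to $\hat g(\kappa)=\int\e^{\i\kappa y}g(y)\d y$. For two such families,
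\begin{equation}\label{cov}
\lim_{t\to\infty}\omega(F_t^\ast F_t')=\la g,g'\ra.
\end{equation}
We call the family {\em slow} if, in addition, $F_t=F_t^\ast$ and $g$ takes values in $\cQ$. Slow families form a real vector space.

\begin{lemma}\label{profiles}
For $A\in\cO_\infty$, the family $\xi_t(f,A)$ has profile $f(y)[A]$. The families \eqref{F1}--\eqref{F3} are slow, with the profiles indicated there.
\end{lemma}

{\bf Proof.} We have $(\cR_t\xi_t(f,A)\Omega)(\kappa)=\hat f_t(\kappa)\hat A(\kappa/t)$, where $\hat f_t(\kappa)=t^{-1}\sum_xf(x/t)\e^{\i\kappa x/t}$ for $|\kappa|\le\pi t$ and $\hat f_t(\kappa)=0$ otherwise. The functions $\hat f_t$ converge pointwise to $\hat f$, and their $L^2$ norms converge to that of $\hat f$ by Parseval's identity. Hence $\hat f_t\to\hat f$ in $L^2$. Since $\hat A$ is bounded and continuous, the first claim follows.

Under $\cR_t$, the evolution $\tau^{st}$ becomes multiplication by $\e^{\i stL(\kappa/t)}$. The Fourier transform of $f(y+sv)$ is $\hat f(\kappa)\e^{-\i s\kappa v}$. Lemma \ref{average} and dominated convergence thus settle \eqref{F1} and \eqref{F2}, once we know that $[q]\in\cQ$.

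Differentiating \eqref{fiber} gives
\begin{equation}\label{cont}
\i L(k)\hat q(k)=(1-\e^{\i k})\hat j(k).
\end{equation}
At $k=0$ this says that $[q]\in\cQ$. For $\phi\in\cQ$ it gives $\i\la(L(k)-L(0))\phi,\hat q(k)\ra=(1-\e^{\i k})\la\phi,\hat j(k)\ra$. Dividing by $-\i k$ and letting $k\to0$, we find
\begin{equation}\label{vq}
v[q]=\Pi[j].
\end{equation}
For the family \eqref{F3} and $0<|\kappa|\le\pi t$, the change of variables $u\to ut$ and \eqref{cont} yield
\[
(\cR_tF_t\Omega)(\kappa)=\int_0^s\e^{\i utL(\kappa/t)}\hat j(\kappa/t)\,\d u
=\frac{(\e^{\i stL(\kappa/t)}-1)\hat q(\kappa/t)}{t(1-\e^{\i\kappa/t})}.
\]
The two expressions give the bound $C\min(1,|\kappa|^{-1})$. By Lemma \ref{average}, the second converges to $(\i\kappa)^{-1}(1-\e^{-\i s\kappa v})[q]$. This is the Fourier transform of the profile in \eqref{F3}, and dominated convergence completes the proof. \qed

\subsection{Gaussian limits}

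We call a family {\em static} if it is a finite sum of fields $\xi_t(1_I,A)$, with $I$ a bounded interval and $A\in\cO_{\rm loc}$ self-adjoint. The next lemma shows that every slow family is close in mean square to a static one.

\begin{lemma}\label{approx}
Let $F_t$ be slow.
\ben
\item $\|\cI F_t\Omega-F_t\Omega\|\to0$.
\item For each $\eta>0$ there is a static family $Y_t$ with $\lim_{t\to\infty}\|(F_t-Y_t)\Omega\|\le\eta$.
\een
\end{lemma}

{\bf Proof.} (1) Let $\psi_t=F_t\Omega$ and let $g$ be the profile. For fixed $u$ we have $\e^{\i uL(\kappa/t)}\hat g(\kappa)\to\hat g(\kappa)$, so $\|(\e^{\i uL}-1)\psi_t\|\to0$. Hence the spectral measure of $L$ for $\psi_t$ converges weakly to the mass $\|g\|^2$ at $0$, and $\liminf\la\psi_t,\e^{-\beta L/2}\psi_t\ra\ge\|g\|^2$. By \eqref{modular}, $\cI\psi_t=\e^{-\beta L/2}\psi_t$. Therefore
\[
\|\cI\psi_t-\psi_t\|^2=2\|\psi_t\|^2-2\la\psi_t,\e^{-\beta L/2}\psi_t\ra\to0.
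\]

(2) Let $\phi\in\cQ$. By Theorem \ref{jacobi} (4) there is a local $B$ with $[B]$, and hence $\Pi[B]$, as close to $\phi$ as we wish. Put $A=u^{-1}\int_0^u\tau^s(B)\d s\in\cO_\infty$. By the mean ergodic theorem and \eqref{fiber}, as $u\to\infty$,
\[
[A]\to\Pi[B],\qquad[\tau^{\i\beta/2}(A)]\to\Pi\e^{-\beta L(0)/2}[B]=\Pi[B].
\]
Thus $\phi$ can be approximated by $[A]$ and $[\tau^{\i\beta/2}(A)]$ simultaneously.

Approximate $g$ by a finite sum $\sum_i1_{I_i}\phi_i$ with $\phi_i\in\cQ$, and apply this to each $\phi_i$. By Lemma \ref{profiles} and \eqref{cov} we obtain $X_t=\sum_i\xi_t(1_{I_i},A^i)$ with
\[
\lim\|(X_t-F_t)\Omega\|\le\eta/2,\qquad\lim\|(\tau^{\i\beta/2}(X_t)-F_t)\Omega\|\le\eta/2.
\]
The second bound, \eqref{modular} and Part (1) give $\lim\|(X_t^\ast-F_t)\Omega\|\le\eta/2$. We may therefore replace each $A^i$ by its real part. Finally, we replace these real parts by local self-adjoint approximants in the norm $\|\cdot\|_1$, at a cost of at most $\eta/2$. \qed

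\begin{lemma}\label{static}
If $Y_t^1,\dots,Y_t^n$ are static with profiles $g_1,\dots,g_n$, then
\[
\lim_{t\to\infty}\omega\big(\e^{\i Y_t^1}\cdots\e^{\i Y_t^n}\big)=\exp\Big(-\frac12\sum_l\|g_l\|^2-\sum_{l<m}\la g_l,g_m\ra\Big).
\]
\end{lemma}

{\bf Proof.} Each $Y_t^l$ is a sum of $O(t)$ centered terms of norm $O(t^{-1/2})$, the term with index $x$ being supported within a fixed distance of $x$. Cut $\zz$ into blocks of length $\lceil t^{1/5}\rceil$ separated by gaps of length $\lceil t^{1/10}\rceil$. Write $Y_t^l=B^l+X^l$, where $B^l=\sum_aB^l_a$ collects the terms indexed by the blocks $a$, and $X^l$ those indexed by the gaps.

By \eqref{cluster} and locality, $\|X^l\Omega\|^2$ and $\|[X^l,B^m]\|$ are $O(t^{-1/10})$. Hence $\|X^lU\Omega\|\to0$, uniformly over products $U$ of at most $n$ factors $\e^{\i sB^m}$ with $|s|\le1$. Duhamel's formula
\[
\e^{\i Y_t^l}-\e^{\i B^l}=\i\int_0^1\e^{\i(1-s)Y_t^l}X^l\e^{\i sB^l}\d s
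\]
now allows us to replace each $Y_t^l$ by $B^l$, starting from the right.

The resulting unitary is a product over $O(t^{4/5})$ blocks. By \eqref{cluster}, its expectation factorizes up to an error $O(t\e^{-ct^{1/10}})$. Since $\|B_a^l\|=O(t^{-3/10})$, the factor of block $a$ is
\[
1-\frac12\sum_l\omega(B_a^lB_a^l)-\sum_{l<m}\omega(B_a^lB_a^m)+O(t^{-9/10}).
\]
By \eqref{cluster} again, $\omega(B_a^lB_a^m)=O(t^{-4/5})$ and $\sum_a\omega(B_a^lB_a^m)=\omega(Y_t^lY_t^m)+o(1)$. We conclude by taking the product and using \eqref{cov}. \qed

\subsection{Main results}

{\bf Proof of Theorem \ref{euler}.} By \eqref{SAB} and the continuity of $\hat A$ and $\hat B$,
\[
S_{A,B}(\kappa/t,t)=\la[A],\e^{-\i tL(\kappa/t)}[B]\ra+o(1),
\]
and both sides are bounded. Apply Lemma \ref{average} (1) with $s=-1$ to $\Pi[B]$, and Lemma \ref{average} (3) to $(1-\Pi)[B]$. This gives Part (1), and also Part (2) when $[B]\in\cQ$. When $[A]\in\cQ$, move the unitary to $[A]$ and use $s=1$. Part (3) is contained in \eqref{cont} and \eqref{vq}. \qed

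{\bf Proof of Theorem \ref{clt}.} By Lemma \ref{profiles}, the $F_t^l$ are slow. Convergence in Part (1) is \eqref{cov}. Since $\cI$ is anti-unitary, Lemma \ref{approx} (1) gives $\la g_l,g_m\ra=\la g_m,g_l\ra$.

Set $\tilde F^l=\cI F_t^l\cI$. A self-adjoint $X\in\cO$ commutes with $\tilde F^l$, so the joint spectral theorem gives
\[
\|(\e^{\i X}-\e^{\i\tilde F^l})\Omega\|\le\|X\Omega-\cI F_t^l\Omega\|.
\]
Given self-adjoint $X^1,\dots,X^n\in\cO$, we replace the factor $\e^{\i X^n}$ next to $\Omega$ by $\e^{\i\tilde F^n}$, commute the latter to the left, and repeat. The result is
\[
\big\|\e^{\i X^1}\cdots\e^{\i X^n}\Omega-\e^{\i\tilde F^n}\cdots\e^{\i\tilde F^1}\Omega\big\|\le\sum_l\|X^l\Omega-\cI F_t^l\Omega\|.
\]
Use this once with $X^l=F_t^l$ and once with the static approximants $X^l=Y_t^l$ of Lemma \ref{approx} (2). By Lemma \ref{approx} (1),
\[
\limsup_{t\to\infty}\big|\omega(\e^{\i F_t^1}\cdots\e^{\i F_t^n})-\omega(\e^{\i Y_t^1}\cdots\e^{\i Y_t^n})\big|\le n\eta.
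\]
The profile of $Y_t^l$ is within $\eta$ of $g_l$. Apply Lemma \ref{static} and let $\eta\to0$. Since the $\la g_l,g_m\ra$ are real, Part (2) follows. \qed

{\bf Proof of Theorem \ref{ent}.} The families $\cS=\xi_t(b,h)$ and $\cS'=\tau^t(\cS)$ are of type \eqref{F1}. Their profiles $g(y)=b(y)[h]$ and $g'(y)=b(y+v)[h]$ satisfy $\|g\|=\|g'\|$ and $\|g-g'\|^2=2\Sigma_b$. Let $V=a\cS+a'\cS'$ with fixed real $a,a'$.

{\em Step 1: the Golden-Thompson inequality is asymptotically saturated.} We claim that
\begin{equation}\label{GT}
\omega(\e^V)=\omega(E_V(1))\big(1+O(t^{-1/2})\big).
\end{equation}
We work in finite volume, with $K=\log\omega_M$ and $\cS'=\tau_M^t(\cS)$. By \eqref{sigma} and Proposition \ref{araki} (1), $\tau_M^z(\cS)-\cS=\int_0^z\tau_M^{\zeta}(\sigma)\d\zeta$ has norm $O(t^{-1/2})$, uniformly in $M$ and in bounded $z$. Applying $\tau_M^t$ gives the same bound for $\cS'$. Hence $\epsilon(s)=\e^{sK}V\e^{-sK}-V$ satisfies $\|\epsilon(s)\|\le Ct^{-1/2}$ on $[0,1]$. The matrix $U(s)=\e^{sK}\e^{sV}$ solves $\partial_sU=(K+V+\epsilon(s))U$. The Dyson expansion in $\epsilon$ and H\"older's inequality for traces yield
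\[
|\tr\,U(1)-\tr\,\e^{K+V}|\le\big(\e^{Ct^{-1/2}}-1\big)\tr\,\e^{K+V}.
\]
Letting $M\to\infty$ gives \eqref{GT}.

{\em Step 2: exponential moments are bounded.} By convexity and unitary invariance,
\[
2\log\tr\,\e^{K+V}\le\log\tr\,\e^{K+2a\cS}+\log\tr\,\e^{K+2a'\cS}.
\]
Deleting one bond changes the logarithm of a partition function by $O(1)$. By sub- and superadditivity, this logarithm equals $np(\beta')+O(1)$ for a homogeneous piece of length $n$, uniformly for bounded $\beta'$. Cut the chain at the jumps of $b$. If $b$ takes the value $b_i\ne0$ on a piece of length $n_i=O(t)$, and $\epsilon_i=2ab_it^{-1/2}$, then Proposition \ref{araki} (3) gives
\[
\log\tr\,\e^{K+2a\cS}=\sum_in_i\big(p(\beta-\epsilon_i)-p(\beta)+\epsilon_ip'(\beta)\big)+O(1)=O(1),
\]
uniformly in $M$ and $t$. With \eqref{GT}, this shows that $\sup_t\omega(\e^V)<\infty$ for all $a,a'$.

{\em Step 3: removal of the expansionals.} The operator $N(s)=E_{-\cS}(s)\e^{s\cS}$ satisfies $N(0)=1$ and
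\[
\partial_sN(s)=N(s)\,\e^{-s\cS}\big(\cS-\tau^{\i\beta s}(\cS)\big)\e^{s\cS}.
\]
By \eqref{sigma}, the bracket is a combination of boundedly many translates of $\int_0^{\i\beta s}\tau^\zeta(\Phi)\d\zeta\in\cO_\infty$, with coefficients $O(t^{-1/2})$. Write this element as a telescoping sum of local ones, and use the first bound of Proposition \ref{araki} (1) with $H'$ a translate of $\cS$. The conjugated bracket is then $O(t^{-1/2})$, uniformly for bounded $s$. By Gronwall's lemma,
\begin{equation}\label{N}
E_{-\cS}(s)=N(s)\e^{-s\cS},\qquad\|N(s)-1\|=O(t^{-1/2}).
\end{equation}
By Step 2 the vectors $\e^V\Omega$ are bounded in $t$. Inserting \eqref{GT} and \eqref{N} in \eqref{td}, we obtain $Z_t=\omega(\e^{-\cS})+o(1)$ and
\begin{equation}\label{three}
\begin{aligned}
Z_t\,\e^{\ES_t(\alpha)}&=\omega\big(\e^{\alpha(\cS-\cS')}\e^{-\cS}\big)+o(1),\\
Z_t\,\e^{\FCS_t(\alpha)}&=\omega\big(\e^{-(1-\alpha)\cS}\e^{-\alpha\cS'}\big)+o(1),\\
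Z_t\,\e^{\VAR_t(\alpha)}&=\omega\big(\e^{-(1-\alpha)\cS-\alpha\cS'}\big)+o(1).
\end{aligned}
\end{equation}

{\em Step 4: passage to the limit.} Let $F_t^1,F_t^2$ be as in Theorem \ref{clt}, and let $(X_1,X_2)$ be a centered Gaussian vector with covariance $\la g_l,g_m\ra$. We claim that
\begin{equation}\label{prod}
\omega\big(\varphi_1(F_t^1)\varphi_2(F_t^2)\big)\to{\mathbb E}\big(\varphi_1(X_1)\varphi_2(X_2)\big)
\end{equation}
for all real continuous $\varphi_l$ such that $\omega(\varphi_l(F_t^l)^2)\to{\mathbb E}(\varphi_l(X_l)^2)<\infty$. For $\varphi_l\in C_0^\infty(\rr)$ this follows from Theorem \ref{clt} (2) by Fourier inversion and dominated convergence. The general case follows by approximation, because
\[
\|(\varphi_l-\chi)(F_t^l)\Omega\|^2\to{\mathbb E}\big((\varphi_l-\chi)(X_l)^2\big)
\]
for every real $\chi\in C_0^\infty(\rr)$.

By Step 2 and uniform integrability, the hypothesis of \eqref{prod} holds for the exponential of any $V$. Hence $Z_t\to\exp(\frac12\|g\|^2)$, and the three right sides of \eqref{three} all converge to $\exp(\frac12\|(1-\alpha)g+\alpha g'\|^2)$. Since $\|g\|=\|g'\|$,
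\[
\tfrac12\|(1-\alpha)g+\alpha g'\|^2-\tfrac12\|g\|^2=-\tfrac12\alpha(1-\alpha)\|g-g'\|^2=-\alpha(1-\alpha)\Sigma_b.
\]
If the jumps are more than $|w|$ apart, then $\int|b(y+w)-b(y)|^2\d y=|w|\sum_i\Delta_i^2$. This proves Part (1).

For Part (2), let $F_t=t^{-1/2}\int_0^t\tau^u(\Phi)\d u$. This family is of type \eqref{F3}, since $\omega(\Phi)=0$. By \eqref{td} and \eqref{N}, $Z_t\,\rho(F_t)=\omega(F_t\e^{-\cS})+o(1)$. Theorem \ref{clt} (1) allows the choice $\varphi_1(x)=x$ in \eqref{prod}. Gaussian integration by parts then gives
\[
\lim_{t\to\infty}\rho(F_t)=-\iint\big(\theta(y+w)-\theta(y)\big)b(y)\,\d y\,\d\mu(w)=\frac\Delta2\int|w|\,\d\mu(w)=G\Delta,
\]
which is the assertion. \qed

\begin{thebibliography}{9999}

\bibitem[AD]{AD} Ampelogiannis, D., Doyon, B.: Long-time dynamics in quantum spin lattices: ergodicity and hydrodynamic projections at all frequencies and wavelengths. arXiv:2112.12747.

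\bibitem[Am]{Am} Ampelogiannis, D.: Application of the theory of $C^\ast$-algebras to the emergence of hydrodynamics in quantum many-body systems. arXiv:2601.08601.

\bibitem[Ar]{Ar} Araki, H.: Gibbs states of a one dimensional quantum lattice. Commun. Math. Phys. {\bf 14}, 120 (1969).

\bibitem[BCP]{BCP} Bluhm, A., Capel, \'A., P\'erez-Hern\'andez, A.: Exponential decay of mutual information for Gibbs states of local Hamiltonians. Quantum {\bf 6}, 650 (2022).

\bibitem[BR]{BR} Bratteli, O., Robinson, D.W.: {\em Operator Algebras and Quantum Statistical Mechanics 1, 2.} Springer, Berlin, 1987, 1996.

\bibitem[CL]{CL} Chen, C.-F., Lucas, A.: Finite speed of quantum scrambling with long range interactions. Phys. Rev. Lett. {\bf 123}, 250605 (2019).

\bibitem[Do]{Do} Doyon, B.: Hydrodynamic projections and the emergence of linearised Euler equations in one-dimensional isolated systems. Commun. Math. Phys. {\bf 391}, 293 (2022); arXiv:2011.00611.

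\bibitem[DM]{DM} Doyon, B., Myers, J.: Fluctuations in ballistic transport from Euler hydrodynamics. Ann. Henri Poincar\'e {\bf 21}, 255 (2020).

\bibitem[DS]{DS} Doyon, B., Spohn, H.: Drude weight for the Lieb-Liniger Bose gas. SciPost Phys. {\bf 3}, 039 (2017).

\bibitem[GN]{GN} Golodets, V.Ya., Neshveyev, S.V.: Gibbs states for AF algebras. J. Math. Phys. {\bf 39}, 6329 (1998).

\bibitem[Go]{Go} Gordin, M.I.: The central limit theorem for stationary processes. Soviet Math. Dokl. {\bf 10}, 1174 (1969).

\bibitem[GV]{GV} Goderis, D., Vets, P.: Central limit theorem for mixing quantum systems and the CCR-algebra of fluctuations. Commun. Math. Phys. {\bf 122}, 249 (1989).

\bibitem[JLP]{JLP} Jak\v si\'c, V., Landon, B., Pillet, C.-A.: Entropic fluctuations in XY chains and reflectionless Jacobi matrices. Ann. Henri Poincar\'e {\bf 14}, 1775 (2013).

\bibitem[Ku]{Ku} Kurtz, T.G.: A limit theorem for perturbed operator semigroups with applications to random evolutions. J. Funct. Anal. {\bf 12}, 55 (1973).

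\bibitem[Ma]{Ma} Matsui, T.: On the algebra of fluctuation in quantum spin chains. Ann. Henri Poincar\'e {\bf 4}, 63 (2003).

\bibitem[NVH]{NVH} Nahum, A., Vijay, S., Haah, J.: Operator spreading in random unitary circuits. Phys. Rev. X {\bf 8}, 021014 (2018).

\bibitem[OX]{OX} Olla, S., Xu, L.: Equilibrium fluctuation for an anharmonic chain with boundary conditions in the Euler scaling limit. Nonlinearity {\bf 33}, 1466 (2020).

\bibitem[Sp1]{Sp1} Spohn, H.: Hydrodynamical theory for equilibrium time correlation functions of hard rods. Ann. Phys. {\bf 141}, 353 (1982).

\bibitem[Sp2]{Sp2} Spohn, H.: {\em Large Scale Dynamics of Interacting Particles.} Springer, Berlin, 1991.

\bibitem[Tr]{Tr} Tran, M.C., et al.: Hierarchy of linear light cones with long-range interactions. Phys. Rev. X {\bf 10}, 031009 (2020).

\bibitem[ZNP]{ZNP} Zotos, X., Naef, F., Prelov\v sek, P.: Transport and conservation laws. Phys. Rev. B {\bf 55}, 11029 (1997).

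\end{thebibliography}
\end{document}
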